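\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\O{\mathcal O}\def\E{\mathcal E}\def\NN{\mathcal N}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\len}{length}

\begin{document}

\title[The least number of real rational curves]{Weighted Yau--Zaslow counts and the least number of real rational curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real Yau--Zaslow formula of Kharlamov and R\u{a}sdeaconu counts with signs the real rational curves in the polarization class of a real K3 surface, and so bounds their number from below. We refine it by letting the sign of a node depend on the component of the real locus that contains it. One of the refined counts turns out to be the exact minimum. This determines the least number of real rational curves in every genus $g\ge3$ and for each of the 66 topological types of the real locus, except for ten spheres in odd genus. For 35 of the types the minimum exceeds the earlier bound in every genus.
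\end{abstract}

\maketitle

\begin{flushright}\small
{\it Le superflu, chose tr\`es n\'ecessaire.}\\ Voltaire, {\it Le Mondain}
\end{flushright}

\section{Introduction}

\subsection{The subject}
Take a generic real K3 surface $X$ with a primitive polarization $L$ of genus $g$, so that $L^2=2g-2$. The system $|L|$ contains finitely many rational curves. Write $\NN_\C$ for their number and $\NN_\R$ for the number of real ones, and put
$$P(q)=\prod_{r\ge1}(1-q^r)^{-1},\qquad Q(q)=\prod_{r\ge1}(1+q^{2r-1}).$$
By the Yau--Zaslow formula \cite{Be,BL}, $\NN_\C$ is the coefficient of $q^g$ in $P(q)^{24}$, whereas $\NN_\R$ varies with $X$. For $g=3$, for instance, $\NN_\R$ tells how many of the 3200 tritangent planes of a real quartic surface are real.

Lower bounds for such numbers come from signed counts. The model is the count of lines on a real hypersurface of degree $2n-1$ in $P^{n+1}$. There the total is $(2n-1)!!$ \cite{FK1,OT}, and Finashin and Kharlamov \cite{FK2} identified the sign of a line with its Segre index and its Welschinger weight. For K3 surfaces, Kharlamov and R\u{a}sdeaconu \cite{KR1} counted curves with the Welschinger sign \cite{We}. Their total $w_g$ depends only on $g$ and $\chi(X_\R)$, and $\NN_\R\ge|w_g|$.

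Behind any such bound stands the question it approximates: {\it how few real curves can there actually be?}

For lines on quintic threefolds, Brazelton \cite{Bra} recently showed that the bound 15 is attained. For K3 surfaces, $|w_g|$ was shown to be attained in a few deformation types \cite{KR2}. In genus 2, where the curves correspond to bitangents of a plane sextic, the question is studied in \cite{BBG}. The general case remained open.

Here we answer it in terms of the topological type $Y$ of $X_\R$. Let $n_+$ be the sum of the positive Euler characteristics of the components of $Y$, let $-n_-$ be the sum of the negative ones, and put $n_0=\frac12(24-n_+-n_-)$. Define integers $m_g(Y)$ by
\begin{equation}\label{mg}
\sum_{g\ge0}m_g(Y)q^g=P(q)^{n_-}\,Q(q)^{n_+}\,P(q^2)^{n_0}.
\end{equation}
We prove that {\it $\NN_\R\ge m_g(X_\R)$ for all $g\ge2$} (Theorem \ref{bound}), and that {\it $m_g(Y)$ is the exact minimum of $\NN_\R$ over the surfaces with real locus $Y$, for all $g\ge3$ and all $Y$ that occur in genus $g$} (Theorem \ref{main}). There is one exception: if $Y$ consists of ten spheres and $g$ is odd, we obtain only the inequality.

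The gain over $|w_g|$ can be large. If $Y$ is a surface of genus 6 together with five spheres, then $w_g=0$ for all odd $g$. Yet every generic quartic of this type has at least 1600 real tritangent planes, and some have exactly 1600.

The inequality comes from a family of invariant counts in which each component of $X_\R$ has its own sign rule (Theorem \ref{weighted}). Signs of this kind were introduced for del Pezzo surfaces by Itenberg, Kharlamov and Shustin \cite{IKS}. We evaluate the counts by the method of Beauville \cite{Be} and its real version \cite{KR1}, now keeping track of connected components. An arithmetic refinement of that method, in a different direction, is given in \cite{PP}.

To attain the bound we pass to elliptic surfaces, as Bryan and Leung \cite{BL} did over $\C$. We view the rational curves as critical points of a Lagrangian fibration. Near an elliptic surface they are then labelled by monomial ideals at the nodes of the singular fibres, and the action of complex conjugation on the labels is explicit (Theorem \ref{near}). It remains to find elliptic surfaces without superfluous real singular fibres, and Cardano's formula supplies them.

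\subsection{Structure of the paper}
Section 2 introduces the weights and expresses the weighted counts as Euler integrals. These are computed in Section 3, which gives the lower bound. Section 4 counts the real curves near an elliptic surface, and Section 5 constructs the elliptic surfaces that we need. Section 6 treats unions of spheres and completes the proof. Section 7 compares the minimum with $|w_g|$ and discusses quartics and large genera.

\subsection{Conventions}\label{conv}
Varieties are complex. A real structure is an antiholomorphic involution, and the subscript $\R$ denotes its fixed locus. Polarizations are ample and primitive, and the real structure reverses their first Chern class.

We call $(X,L)$ {\it generic} if all members of $|L|$ are integral and all rational members are nodal. By Chen's theorem \cite{Ch}, the non-generic pairs lie in a countable union of proper analytic subsets of the local deformation space. So generic real pairs are dense among the real ones.

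A real node of a curve is {\it cross-like} if its branches are real and {\it solitary} otherwise. Euler characteristics of spaces are taken with compact supports, and we use Fubini's theorem for integrals $\int\cdot\,d\chi$ \cite{Vi}.

Let $\Sigma_p$ be the closed orientable surface of genus $p$. By the classification of Kharlamov and Nikulin (see \cite{Ni,DIK}), the real locus of a K3 surface is one of the following 66 surfaces: $\varnothing$; two tori; $kS^2$ with $1\le k\le10$; or $\Sigma_{\alpha+1}\sqcup kS^2$, where $(\alpha,k)$ is a pair of non-negative integers not exceeding, coordinatewise, one of
\begin{equation}\label{five}
(9,1),\quad(5,5),\quad(1,9),\quad(6,2),\quad(2,6).
\end{equation}

\section{\`A l'ombre des jacobiennes}

In this section and the next, $(X,L)$ is real and generic, and $g\ge2$.

\subsection{Weights}
A {\it colouring} is a locally constant function $z:X_\R\to\{\pm1\}$. Put $i(x)=1$ if $x$ is a solitary node and $i(x)=-1$ if it is cross-like. The {\it weight} of a real rational curve $C\in|L|$ is
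$$w_z(C)=\prod_{x}i(x)z(x),$$
where $x$ runs over the real nodes of $C$. Let $W_z$ be the sum of the weights of all these curves. For $z=-1$ the weight is the Welschinger sign, and $W_z=w_g$.

The {\it Euler colouring} $z_*$ equals $-1$ on the components of negative Euler characteristic and $1$ on the others.

\subsection{The relative compactified Jacobian}\label{jac}
For any polarized K3 surface, let $M=M(X,L)$ be the moduli space of stable one-dimensional sheaves $\E$ with $c_1(\E)=L$ and $\chi(\E)=1$. Stability here means that every proper subsheaf has $\chi\le0$, and it coincides with semistability. The space $M$ is smooth, projective and symplectic, of dimension $2g$ \cite{Mu,HL}. Taking the Fitting support gives a morphism $\pi:M\to|L|$.

For generic $(X,L)$, the fibre over $C$ consists of the torsion-free rank one sheaves on $C$ with $\chi=1$. If $C$ is rational, with normalization $\nu:P^1\to C$, this fibre contains the distinguished point
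$$\E_C=\nu_*\O_{P^1}.$$

Let $H=X^{[g]}$ be the Hilbert scheme, and let $\mathcal C$ be the projective scheme of pairs $(C,Z)\in|L|\times H$ with $Z\subset C$. The Abel map $\mathcal C\to M$ sends $(C,Z)$ to $\mathcal Hom(I_{Z,C},\O_C)$. Its fibre over $\E$ is the projective space of sections of $\E$ \cite{AK}. The variety $M$ is irreducible, and the correspondence $\mathcal C$ defines a birational map $f:M\dashrightarrow H$ \cite[Proposition 1.3]{Be}. All these objects are real.

For $Z\in H_\R$ put
$$\sigma_z(Z)=\prod_{x\in X_\R}z(x)^{\len_xZ}.$$
This function is locally constant, because points of a real subscheme leave $X_\R$ in conjugate pairs.

\begin{lemma}\label{tau}
There is a locally constant function $\tau_z:M_\R\to\{\pm1\}$ with $\tau_z(\E)=\sigma_z(Z)$ whenever $\E$ is the image of $(C,Z)\in\mathcal C_\R$. For a real rational curve $C$, the value $\tau_z(\E_C)$ is the product of $z(x)$ over its real nodes.
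\end{lemma}

\begin{proof}
A sheaf $\E\in M_\R$ is simple, so the real structure lifts to an antilinear automorphism of $\E$ with square $\pm1$. The sign is $+$, since otherwise $h^0(\E)$ and $h^1(\E)$ would both be even. Hence the fibres of $\mathcal C_\R\to M_\R$ are non-empty real projective spaces. A locally constant function descends along a surjection of compact spaces with connected fibres, and this defines $\tau_z$. Finally, $\E_C$ is dual to the conductor, which is the ideal of the set of nodes.
\end{proof}

\subsection{Integration along the fibres}

\begin{lemma}\label{fibre}
Let $C\in|L|_\R$ and $J=\pi^{-1}(C)$. Then $\int_{J_\R}\tau_z\,d\chi$ equals $w_z(C)$ if $C$ is rational, and $0$ otherwise.
\end{lemma}

\begin{proof}
Let $T$ be the maximal compact connected subgroup of $\Pic^0(C)_\R$. It is a torus acting on $J_\R$, and it preserves $\tau_z$ because it is connected. So we may integrate over its fixed locus only.

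Let $\nu:\widetilde C\to C$ be the normalization. If $\E\otimes N\cong\E$, then $\nu^*N$ is trivial, since $\nu^*\E$ modulo torsion is a line bundle. The homomorphism $\Pic^0(C)\to\Pic^0(\widetilde C)$ is surjective, and the real locus of its kernel has finitely many components. Hence $T$ maps onto the identity component of $\Pic^0(\widetilde C)_\R$. If $\widetilde C$ has positive genus, $T$ therefore has no fixed points.

Now let $C$ be rational, with $a$ cross-like nodes. Then $T$ has one circle factor for each solitary node and for each conjugate pair of nodes. Its fixed points are the real sheaves that fail to be locally free at all these nodes. Such a sheaf is the kernel of a map
$$\nu_*\O_{P^1}(a)\longrightarrow\bigoplus\nolimits_{x\text{ cross-like}}\C_x,$$
given at each $x$ by a real functional, up to scale, on the two-dimensional fibre of $\nu_*\O_{P^1}(a)$. So the fixed locus is a continuous image of $(P^1_\R)^a$. It is connected and contains $\E_C$, and $\tau_z$ is constant on it.

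The sheaves that are locally free at exactly $j$ given cross-like nodes form a stratum $(\R^*)^j$. The fixed locus thus has Euler characteristic $\sum_j\binom aj(-2)^j=(-1)^a$. By Lemma \ref{tau}, the integral is $(-1)^a\tau_z(\E_C)=w_z(C)$.
\end{proof}

Fubini's theorem for $\pi$ now gives the following.

\begin{proposition}\label{integral}
$W_z=\int_{M_\R}\tau_z\,d\chi$.\qed
\end{proposition}

\section{Proof of $\NN_\R\ge m_g$}

\subsection{Birational maps and real components}
It is shown in \cite{KR1} that $M_\R$ and $H_\R$ are diffeomorphic. We need to know how the diffeomorphism acts on components. For this we carry out over $\R$ the construction of Huybrechts \cite[Theorem 4.6]{Hu}.

\begin{lemma}\label{bir}
Let $x_1,\dots,x_s\in M_\R$ be points at which $f$ is a local isomorphism. There is a diffeomorphism $M_\R\to H_\R$ taking the component of each $x_j$ to the component of $f(x_j)$.
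\end{lemma}

\begin{proof}
Both varieties are irreducible holomorphic symplectic, so $f$ is an isomorphism in codimension one. Take a real ample bundle $A'$ on $H$ and let $A=f^*A'$. The two bundles have the same section ring. By \cite[Theorem 4.6]{Hu} they also have the same Hilbert polynomial and the same positive Beauville--Bogomolov square. Kodaira vanishing on $H$ gives
\begin{equation}\label{chi}
h^0(A^n)=\chi(A^n)\qquad(n\ge1).
\end{equation}
Replace $A'$ by a high power. Then the section ring is generated in degree one, and by Matsusaka's theorem $A$ is very ample on every deformation of $M$ on which it is ample.

The deformation space of $(M,A)$ is smooth and real, and its very general point has Picard number one. So it contains a real disc $D$ through the origin in which all but countably many fibres $M_t$ have Picard number one. On those fibres $A_t$ is ample, by the projectivity criterion \cite[Theorem 3.11]{Hu}, and $h^0(A_t^n)=\chi(A^n)$.

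Let $R_n$ be the stalk at $0\in D$ of the direct image of the $n$-th power of the deformed bundle. It is a free $\O_{D,0}$-module of rank $\chi(A^n)$, and $R_n/tR_n$ embeds in $H^0(A^n)$. By \eqref{chi} this embedding is onto. By Nakayama's lemma, $R=\bigoplus R_n$ is generated by $R_1$. After shrinking $D$, therefore, $\Proj R$ is a flat real projective family $\{H_t\}$ with $H_0=H$. Its fibres near $0$ are smooth and connected.

A basis of $R_1$ defines a real meromorphic map $\Psi$ from the first family to the second. It extends $f$ and is holomorphic near each $x_j$. Take a small real $t$ for which $M_t$ has Picard number one. Then $\Psi_t$ is the embedding of $M_t$ by $|A_t|$, and so is a real isomorphism $M_t\to H_t$. Compose it with the diffeomorphisms $M_\R\cong(M_t)_\R$ and $(H_t)_\R\cong H_\R$ given by the two families. The claim about components follows from the continuity of $\Psi$ at the points $x_j$.
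\end{proof}

\begin{cor}\label{transfer}
$W_z=\int_{H_\R}\sigma_z\,d\chi$.
\end{cor}

\begin{proof}
Every component of $M_\R$ is Zariski dense in $M$. So it contains a point $x$ at which $f$ is a local isomorphism and is given by the correspondence $\mathcal C$. At such a point $\tau_z(x)=\sigma_z(f(x))$. Apply Lemma \ref{bir} and Proposition \ref{integral}.
\end{proof}

\subsection{Monomial ideals}
A function $\varphi$ on a surface defines a function
$$\widehat\varphi(Z)=\sum_p\len_p(Z)\,\varphi(p)$$
on each of its Hilbert schemes of points. The next lemma is standard, and we use it twice.

\begin{lemma}\label{monomial}
On $(\C^2)^{[n]}$, $n\ge1$, the function $\widehat x$ has no critical points. The critical points of $\widehat{xy}$ are non-degenerate. They are the monomial ideals, and they are also the fixed points of the action $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$ of $\C^*$.

All of them are real for the structure $(x,y)\mapsto(\bar x,\bar y)$. For the structures $(x,y)\mapsto\pm(\bar y,\bar x)$, the real ones correspond to self-conjugate partitions of $n$.
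\end{lemma}

\begin{proof}
The form $dx\wedge dy$ induces a symplectic form on the Hilbert scheme, and the Hamiltonian flow of $\widehat\varphi$ is induced by that of $\varphi$. For $\varphi=x$ the flow is a translation, which fixes no finite subscheme.

For $\varphi=xy$ it is the above action. The fixed subschemes are supported at the origin, so the fixed locus is compact. Each of its components then contains a fixed point of $(\C^*)^2$, that is, a monomial ideal. The weights of our action at a monomial ideal are plus and minus the hook lengths of its partition \cite[Proposition 5.8]{Na}. None of them is zero, so the fixed point is isolated and non-degenerate. Lastly, exchanging the axes transposes the partition.
\end{proof}

Partitions are counted by $P(q)$, and self-conjugate partitions by $Q(q)$.

\subsection{The weighted formula}

\begin{theorem}\label{weighted}
For every colouring $z$, the count $W_z$ is the coefficient of $q^g$ in
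$$P(q^2)^{(24-\chi(X_\R))/2}\prod_{F}Q\bigl(z(F)\,q\bigr)^{\chi(F)},$$
where $F$ runs over the components of $X_\R$.
\end{theorem}

\begin{proof}
We compute the integral of Corollary \ref{transfer} by stratifying the real Hilbert schemes according to the support.

At a real point, the rotations in real local coordinates act on the space of real punctual subschemes. By Lemma \ref{monomial}, the fixed points correspond to self-conjugate partitions. So a point of $F$ contributes the series $Q(z(F)q)$. A pair of conjugate points contributes $P(q^2)$, and these pairs form a space of Euler characteristic $\frac12(24-\chi(X_\R))$.

Unordered $j$-tuples of distinct points in a space of Euler characteristic $e$ form a space of Euler characteristic $\binom ej$. Summing over all supports therefore raises each local series to the power $e$.
\end{proof}

\begin{theorem}\label{bound}
For every generic real $(X,L)$ of genus $g\ge2$,
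$$\NN_\R\ge W_{z_*}=m_g(X_\R).$$
\end{theorem}

\begin{proof}
We have $\frac12(24-\chi(X_\R))=n_0+n_-$ and $Q(-q)^{-1}P(q^2)=P(q)$. So for $z=z_*$ the series of Theorem \ref{weighted} is \eqref{mg}.
\end{proof}

\section{Rational curves near an elliptic surface}

Let $p:X_0\to P^1$ be a real elliptic K3 surface with a real section $S$ and 24 irreducible nodal fibres. Let $n_\times$ and $n_\bullet$ be the numbers of real singular fibres with a cross-like and with a solitary node, respectively. Write $F$ for a fibre, fix $g\ge3$, and put $L=\O(S+gF)$.

Then $L^2=2g-2$, $L\cdot F=1$ and $L\cdot S=g-2>0$, so $L$ is a polarization. Also $|L|=S+|gF|=\Sym^gP^1$.

The deformation space $B$ of $(X_0,L)$ is smooth and real. The spaces $M_b=M(X_b,L_b)$ form a smooth projective real family over $B$ \cite{Mu}, \cite[Section 6.2]{HL}, with support maps $\pi_b$. Since $M_b$ is connected for generic $b$, so is $M_0$.

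\subsection{The central moduli space}

\begin{lemma}\label{FM}
There is a real isomorphism $X_0^{[g]}\to M_0$ under which $\pi_0$ becomes the map $X_0^{[g]}\to\Sym^gP^1$ induced by $p$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the relative Fourier--Mukai transform of the fibration \cite{Bri}. It is an autoequivalence of the derived category and commutes with complex conjugation. The sheaf $\Phi(\O_x)$ is torsion-free of rank one on the fibre through $x$, with $\chi=0$, and $\Phi(\O_{X_0})[1]$ is a line bundle on $S$. Twisting by a multiple of $F$, we arrange that this bundle is $\O_S$.

For $Z\in X_0^{[g]}$, the object $\E_Z=\Phi(I_Z)[1]$ is then a sheaf, and it fits into an exact sequence
$$0\to\Phi(\O_Z)\to\E_Z\to\O_S\to0.$$
So $\chi(\E_Z)=1$, and the support of $\E_Z$ is $S$ plus the fibres through the points of $Z$, counted with multiplicities.

To check stability, suppose that $\E'\subsetneq\E_Z$ has $\chi(\E')\ge1$. The sheaf $\Phi(\O_Z)$ is an iterated extension of stable sheaves $\Phi(\O_x)$ with $\chi=0$, so its subsheaves have $\chi\le0$. Proper subsheaves of $\O_S$ also have $\chi\le0$. Hence $\E'$ maps onto $\O_S$, and $\E_Z/\E'$ is a non-zero quotient of $\Phi(\O_Z)$ with $\chi=0$. Such a quotient maps onto some $\Phi(\O_x)$. This is impossible, because
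$$\Hom(\E_Z,\Phi(\O_x))=\Ext^{-1}(I_Z,\O_x)=0.$$

We obtain a real morphism $X_0^{[g]}\to M_0$, injective since $\Phi$ is an equivalence. Both varieties are smooth, projective and connected of dimension $2g$, so it is an isomorphism.
\end{proof}

\subsection{Curves as critical points}

\begin{lemma}\label{rankzero}
If $C\in|L_b|$ is an integral nodal rational curve, then $d\pi_b=0$ at $\E_C$.
\end{lemma}

\begin{proof}
Near a node $xy=0$, the sheaf $\E_C$ is the cokernel of the diagonal matrix with entries $x,y$. A first order deformation of this matrix changes its determinant by an element of the ideal $(x,y)$. So the image of $d\pi_b$ consists of sections of $\O_C(C)=\omega_C$ that vanish at all the nodes. These are holomorphic forms on the normalization $P^1$, and hence are zero.
\end{proof}

\begin{theorem}\label{near}
For all generic real $(X_b,L_b)$ close enough to $(X_0,L)$, the number $\NN_\R$ is the coefficient of $q^g$ in
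$$P(q)^{n_\times}\,Q(q)^{n_\bullet}\,P(q^2)^{(24-n_\times-n_\bullet)/2}.$$
\end{theorem}

\begin{proof}
Identify $M_0$ with $X_0^{[g]}$ by Lemma \ref{FM}. Let $t$ be an affine coordinate on the base $P^1$, viewed as a function on $X_0$. Then $\widehat t$ is the pull-back under $\pi_0$ of an affine coordinate on $\Sym^gP^1$.

Near a given $Z$, the Hilbert scheme is a product of local Hilbert schemes, one for each point of the support, and $\widehat t$ is a sum over the factors. In suitable coordinates, $t-t_0=x$ at a smooth point of a fibre and $t-t_0=xy$ at a node. Fix such coordinates at the 24 nodes. Let $\mathcal Z$ be the finite set of subschemes of length $g$ that are supported at the nodes and are monomial there.

For any $Z$ we can choose $t$ finite on its support. By Lemma \ref{monomial}, $Z$ is a critical point of $\widehat t$ exactly when $Z\in\mathcal Z$, and it is then non-degenerate. In particular, all zeros of $d\pi_0$ belong to $\mathcal Z$.

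Choose small disjoint neighbourhoods $U_Z$ of the points $Z\in\mathcal Z$ in the total space of the family $\{M_b\}$, permuted by the real structure. By properness, for $b$ near $0$ all zeros of $d\pi_b$ lie in their union. Trivializing the family of linear systems, extend $\widehat t$ to a function on $U_Z$ whose restriction to each $M_b$ factors through $\pi_b$. By the implicit function theorem, this restriction has a single critical point in $U_Z$. So $U_Z$ contains at most one zero of $d\pi_b$.

By Lemma \ref{rankzero}, sending a rational curve $C$ to the $Z$ with $\E_C\in U_Z$ is an injection from the set of rational curves in $|L_b|$ to $\mathcal Z$. Both sets are counted by $P(q)^{24}$, so it is a bijection. For real $b$ it commutes with conjugation. Hence $\NN_\R$ is the number of real elements of $\mathcal Z$.

By the real Morse lemma, we may take the real structure to be $(\bar x,\bar y)$ at a cross-like node and $\pm(\bar y,\bar x)$ at a solitary one. By Lemma \ref{monomial}, these nodes contribute $P(q)$ and $Q(q)$, respectively. At a pair of conjugate nodes one ideal determines the other, which gives $P(q^2)$.
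\end{proof}

\section{La formula di Cardano}

In view of Theorem \ref{near}, we want elliptic surfaces with $n_\times=n_-$ and $n_\bullet=n_+$. The topological types of real elliptic surfaces with a section are known \cite{BM}, but we must also control the number of real singular fibres. So we give explicit equations
\begin{equation}\label{W}
y^2=x^3+a(t)x+b(t),\qquad\Delta=4a^3+27b^2.
\end{equation}
Here $a,b,\Delta$ are regarded as real binary forms of degrees $8,12,24$. If $\Delta$ has only simple zeros, \eqref{W} defines a surface of the kind considered in Section 4.

\subsection{Five singular models}
Take real cubic polynomials $A(t)=\sum\lambda_jt^j$ and $B(t)=\sum\mu_jt^j$, and put
\begin{equation}\label{cardano}
a=-3tAB,\qquad b=-tA^3-t^2B^3.
\end{equation}
For $t=s^3$, the cubic in \eqref{W} then has the root $sA+s^2B$, and
$$\Delta=27t^2(A^3-tB^3)^2.$$
Assume that $\lambda_0\mu_3\ne0$ and that $A,B$ have no common real zero. The real zeros of $\Delta$ are then $0$, $\infty$, and the cubes of the real roots of
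$$G(s)=A(s^3)-sB(s^3).$$
At a real root of $G$ we have $B\ne0$, and the cubic equals
\begin{equation}\label{double}
(x+s^2B)^2(x-2s^2B).
\end{equation}

\begin{lemma}\label{signs}
For each pair $(\alpha,k)$ in \eqref{five}, one can choose $A,B$ as above so that $G$ has exactly $\alpha+k$ real roots, all simple, with $B(s^3)<0$ at $\alpha$ of them and $B(s^3)>0$ at the other $k$.
\end{lemma}

\begin{proof}
The exponents in $G$ are $0,1,3,4,6,7,9,10$. Give the coefficient of $s^n$ the absolute value $\theta^{n^2}$, with $\theta>0$ small. By the Newton polygon method, the roots of $G$ are simple and are asymptotic to the non-zero roots of the seven binomials formed by consecutive terms. A root is real exactly when the corresponding root of the binomial is real. The binomial contains one term $\mu_js^{3j+1}$ of $sB(s^3)$, and this term dominates at the root. So $B(s^3)$ is non-zero there and has the sign of $\mu_js^j$.

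The binomial $\lambda_j-\mu_js$ gives one real root. There $B$ has the sign of $\mu_j$ for even $j$, and the sign of $\lambda_j$ for odd $j$.

The binomial $\lambda_{j+1}s^2-\mu_j$ gives two real roots if $\mu_j\lambda_{j+1}>0$, and none otherwise. For $j=0,2$, the value of $B$ at both roots has the sign of $\mu_j$. For $j=1$, the two values have opposite signs.

Take $\mu_1\lambda_2>0$ and $\mu_2\lambda_3>0$. The last three binomials give four roots at which $B$ has the sign of $\mu_2$. The middle one gives a root of each kind. If $\mu_0\lambda_1>0$, the first three give four roots at which $B$ has the sign of $\mu_0$. If $\mu_0\lambda_1<0$, they give one root of each kind. The first option yields $(9,1)$, $(5,5)$, $(1,9)$, and the second yields $(6,2)$, $(2,6)$.
\end{proof}

\subsection{Perturbation}

\begin{proposition}\label{models}
Let $Y$ be a type from Subsection \ref{conv} that has a non-spherical component. There is a real elliptic K3 surface with a real section, 24 nodal fibres and real locus $Y$, for which $n_\times=n_-$ and $n_\bullet=n_+$.
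\end{proposition}

\begin{proof}
For two tori, take a small perturbation of $a=-(1+t^2)^4$, $b=0$. Then $\Delta<0$ on $P^1_\R$, every real fibre consists of two circles, and $n_\times=n_\bullet=0$.

Now let $Y=\Sigma_{\alpha+1}\sqcup kS^2$. Start from \eqref{cardano}, with $A,B$ given by Lemma \ref{signs} for a pair in \eqref{five} that dominates $(\alpha,k)$. Let $t_i$ be the cubes of the real roots of $G$. There are at most ten of them, and each is a non-degenerate minimum of $\Delta$ with value zero. For small $\varepsilon>0$ put
$$a_\varepsilon=a+\varepsilon(1+t^8),\qquad b_\varepsilon=b+\varepsilon t\varphi(t),\qquad\deg\varphi\le10.$$

The new discriminant $\Delta_\varepsilon$ is positive near $t=0$. Indeed, there $|b_\varepsilon|\ge c|t|$ and $a_\varepsilon\ge\varepsilon-c'|t|$, with constants $c,c'>0$ independent of $\varepsilon$. The same argument applies near $t=\infty$.

At $t_i$, the derivative of $\Delta_\varepsilon$ with respect to $\varepsilon$ at $\varepsilon=0$ is $12a^2(1+t^8)+54bt\varphi$, and $b(t_i)\neq0$. By interpolation we can choose $\varphi$ to give these derivatives any prescribed signs. If the sign is positive, $\Delta_\varepsilon$ has no real zeros near $t_i$. If it is negative, $\Delta_\varepsilon$ has two simple real zeros there, and the curve $x^3+a_\varepsilon x+b_\varepsilon=0$ acquires a small oval between them.

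Create ovals at $\alpha$ of the points with $B<0$ and at $k$ of the points with $B>0$, and nowhere else. A further small perturbation makes the non-real zeros of $\Delta_\varepsilon$ simple.

The real locus of \eqref{W} is a double cover of the region where the cubic is non-negative. Away from the ovals each real fibre is one circle, so without ovals the real locus would be a torus. Now use \eqref{double}. If $B>0$, the double root is the smaller one. The oval then bounds a disc of the region, and gives a sphere with two solitary nodes of fibres on it. If $B<0$, the oval bounds a hole in the region, and gives a handle with two cross-like nodes. So the real locus is $Y$, and $n_\times=2\alpha=n_-$, $n_\bullet=2k=n_+$.
\end{proof}

Small deformations preserve the type of the real locus. So Theorem \ref{near} and Proposition \ref{models} give the following.

\begin{cor}\label{sharp1}
If $Y$ has a non-spherical component, then for every $g\ge3$ there is a generic real $(X,L)$ of genus $g$ with $X_\R\cong Y$ and $\NN_\R=m_g(Y)$.\qed
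\end{cor}

\section{Unions of spheres}

If $X_\R=kS^2$, $0\le k\le10$, the Euler colouring is $1$, and a curve without cross-like nodes has weight $1$. We exclude cross-like nodes by shrinking the spheres to points. Degenerations were used for the same purpose in \cite{KR2}.

\subsection{Surfaces with finitely many real points}
Let $N_0=\langle2\rangle^2\oplus\langle-2\rangle^{10}$, with orthogonal basis $e_1,\dots,e_{12}$, and let
$$N=N_0+\Z\cdot\tfrac12(e_1+\dots+e_{12}).$$
This is an even lattice of signature $(2,10)$. Its dual consists of the vectors $\frac12\sum x_ie_i$ with integers $x_i$ of even sum. So its discriminant group is $(\Z/2)^{10}$, and all vectors of the dual have integer square. By Nikulin's classification \cite{Ni}, $N$ is the $(-1)$-eigenlattice of the involution $c$ of the K3 lattice that corresponds to the empty real locus.

\begin{lemma}\label{nodal}
Let $\ell$ be a primitive vector in the span of $e_1,\dots,e_{12-k}$, with $\ell^2=2g-2>0$. Assume that one of these $12-k$ coordinates of $\ell$ is even. Then there is a real K3 surface $X_0$ with exactly $k$ nodes and no other real points, with a polarization $L$ of genus $g$ such that all members of $|L|$ are integral. The nodes are real, with local equation $x_1^2+x_2^2+x_3^2=0$.
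\end{lemma}

\begin{proof}
Let $\Lambda$ be spanned by $\ell,e_{13-k},\dots,e_{12}$. It is primitive in $N_0$. No vector of $\Lambda\otimes\mathbb Q$ has all twelve coordinates in $\frac12+\Z$, because $\ell$ has both an even and an odd coordinate among the first $12-k$. So $\Lambda$ is primitive in $N$.

Choose a very general real $c$-invariant vector $\omega_+$ of positive square, and a very general $\omega_-\in N\otimes\R$ that is orthogonal to $\Lambda$ and has the same square. By the surjectivity of the period map, $\omega_++i\omega_-$ is the period of a marked K3 surface $\widetilde X$. Its Picard lattice is $\Lambda$, and we may assume that $\ell$ is nef. Since $c=-1$ on $\Lambda$, the Torelli theorem shows that $c$ is induced by a real structure (see \cite{DIK}). Its real locus is empty.

The roots of $\Lambda$ orthogonal to $\ell$ are $\pm e_{13-k},\dots,\pm e_{12}$. They give $k$ disjoint real $(-2)$-curves without real points. Contracting these curves yields $X_0$, and $\ell$ descends to a polarization $L$. Every other irreducible curve on $\widetilde X$ has positive intersection with $\ell$, so $\ell$ enters its class with a positive integer coefficient. Hence a divisor of class $\ell$ contains exactly one such curve, with multiplicity one.
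\end{proof}

\begin{proposition}\label{sharp2}
Under the assumptions of Lemma \ref{nodal}, there is a generic real $(X,L)$ of genus $g$ with $X_\R\cong kS^2$ and $\NN_\R=m_g(kS^2)$.
\end{proposition}

\begin{proof}
The deformation space of $(X_0,L)$ is smooth and maps submersively to the product of the local deformation spaces of the nodes (see \cite{BW}). So arbitrarily close to $X_0$ there are generic real surfaces in which each node is smoothed as $x_1^2+x_2^2+x_3^2=\varepsilon$ with $\varepsilon>0$. Their real locus is $kS^2$.

We claim that, close enough to $X_0$, no real rational curve in $|L|$ has a real point on its normalization. Otherwise, mark such a point on each curve of a sequence, and pass to a limit of one-pointed stable maps of genus zero. The image cycle of the limit belongs to $|L|$ and so is integral. Thus exactly one component of the source is not contracted, and it is mapped birationally. With only one marked point, stability allows no contracted components. The limit is therefore the normalization of a real curve in $X_0$, and its marked point is real. This curve has infinitely many real points, whereas $X_0$ has only $k$.

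So the real rational curves have no cross-like nodes, and all have weight $1$. By Theorem \ref{bound}, $\NN_\R=W_{z_*}=m_g(kS^2)$.
\end{proof}

\subsection{The minimum}

\begin{theorem}\label{main}
Let $g\ge3$, and let $Y$ be the real locus of some polarized real K3 surface of genus $g$. If $Y=10S^2$, assume that $g$ is even. Then the minimum of $\NN_\R$ over all generic real $(X,L)$ of genus $g$ with $X_\R\cong Y$ equals $m_g(Y)$.
\end{theorem}

\begin{proof}
By Theorem \ref{bound} and Corollary \ref{sharp1}, only the types $kS^2$, $0\le k\le10$, remain. By Proposition \ref{sharp2}, it suffices to find $\ell$ as in Lemma \ref{nodal}. Put $n=g-1$.

For $k\le9$, take
$$\ell=\tfrac{n+1}2e_1+\tfrac{n-1}2e_3\quad(n\text{ odd}),\qquad
\ell=\tfrac n2e_1+e_2+(\tfrac n2-1)e_3\quad(n\text{ even}).$$

For $k=10$, the $(-1)$-eigenlattice of the real structure is even and positive definite, of rank 2 and determinant 4 \cite{Ni}. So it is $\langle2\rangle^2$. It contains the polarization, whence $n=u^2+v^2$ with $u,v$ coprime. Since $n$ is odd, one of $u,v$ is even, and we take $\ell=ue_1+ve_2$.
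\end{proof}

\section{A closer look at the minimum}

\subsection{Comparison with the Welschinger count}
By Theorem \ref{weighted}, $|w_g|$ is obtained from \eqref{mg} by replacing as many factors $P(q)Q(q)$ as possible by $P(q^2)$. All coefficients of $P(q)Q(q)-P(q^2)$ in positive degrees are positive. Hence $m_g=|w_g|$ if $n_+n_-=0$, and $m_g>|w_g|$ in every genus for the remaining 35 types.

\begin{cor}
In the range of Theorem \ref{main}, the bound $|w_g|$ is attained on a surface with real locus $Y$ if and only if $Y$ does not contain both a sphere and a component of genus at least two. A generic surface with real locus $Y$ and no real rational curve in $|L|$ exists if and only if $g$ is odd and $Y$ is empty or a union of tori.\qed
\end{cor}

\subsection{The case of quartics}
For $g=3$, formula \eqref{mg} gives the following least numbers of real tritangent planes of a generic real quartic surface.
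$$
\begin{array}{c|cccccc}
Y&S^2&\Sigma_2\sqcup S^2&\Sigma_{10}&\Sigma_2\sqcup9S^2&\Sigma_6\sqcup5S^2&\Sigma_{10}\sqcup S^2\\\hline
|w_3|&24&0&1536&640&0&1152\\
m_3&24&64&1536&1280&1600&1920
\end{array}
$$

\subsection{Large genera}
Let $n_++n_->0$. The series \eqref{mg} is then $1/(1-q)$ times a series with non-negative coefficients, so $m_g$ is non-decreasing. For $q=e^{-y}$ and $y\to0^+$, its logarithm is asymptotic to $\pi^2(24+3n_-+n_+)/24y$. The Hardy--Ramanujan Tauberian theorem gives
$$\log m_g(Y)\sim\pi\sqrt{(24+3n_-+n_+)\,g/6},$$
to be compared with $\log\NN_\C\sim4\pi\sqrt g$. For $Y=\Sigma_6\sqcup5S^2$, the ratio $\log m_g/\log\NN_\C$ tends to $\sqrt{2/3}$. The bound $|w_g|$ gives only the ratio $\frac12$ along even $g$.

Theorem \ref{main} fixes the topology of $X_\R$ but not the deformation class of $(X,L)$. We have not determined the minimum in each deformation class separately, nor for ten spheres in odd genus.

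\end{document}
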